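# Automorphisms of real algebraic varieties: jet transitivity in all dimensions, and rigid rational threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Huisman and Mangolte proved that the automorphism group of a nonsingular compact real rational surface is transitive on configurations of curvilinear subschemes. We extend this to arbitrary finite subschemes, with simultaneous $C^\infty$ approximation, on a large class of varieties of every dimension $n\ge2$. We also show that the theorem does not extend to all rational varieties: there is a nonsingular compact real rational threefold whose automorphisms have a common fixed point. This answers negatively a question of Kollár and Mangolte.

## 1. Introduction

A *variety* $X$ is the real locus of an integral projective $\mathbb R$-scheme whose real points are Zariski dense. Thus $X$ is compact, and it may be singular. A map is *regular* if it is a rational map defined at every real point. The group $\operatorname{Aut}(X)$ consists of the regular bijections $X\to X$ with regular inverse.

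### Previous results

* For a nonsingular rational surface $X$, Huisman and Mangolte [HM10] proved that $\operatorname{Aut}(X)$ is transitive on tuples of curvilinear subschemes with given lengths and distinct supports. They also treated the nonsingular locus of weighted blow-ups of such surfaces.
* For nonsingular rational surfaces, Kollár and Mangolte [KMa] proved that $\operatorname{Aut}(X)$ is dense in $\operatorname{Diff}(X)$, also with finitely many marked points.
* Blanc and Mangolte [BM, Theorem 1] proved that the automorphism group of a nonsingular surface is infinitely transitive on each connected component if and only if the surface is geometrically rational with at most three components.
* In higher dimension, density for spheres and tori follows from work of Lukackiĭ [L77, L79], as explained in [KMa]. The paper [L77] also treats $\mathbb{RP}^n$. Infinite transitivity on $S^n$ is noted in [Ma].

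Kollár and Mangolte write: "It is not clear to us what happens with other varieties birational to $\mathbb P^n$" [KMa, Introduction]. We know of no later answer. The recent approximation theorems [DHKW, JC] use holomorphic automorphisms or flows, which are not algebraic in general.

### New results

A *model* of $X$ is an integral quasi-projective $\mathbb R$-scheme $\mathcal X$, together with a birational map to the scheme defining $X$ that is an isomorphism between Zariski neighbourhoods of the real loci.

**Definition.** A *circle chart* of $X$ consists of a model $\mathcal X$, a function $a\in\mathcal O(\mathcal X)$, and an isomorphism
$$\mathcal X_a:=\{a\neq0\}\;\cong\;\operatorname{Spec}\Lambda[u,v]/(u^2+v^2-r),$$
where $\Lambda$ is a finitely generated $\mathbb R$-algebra and $a,r\in\Lambda^\times$. It is a chart *at* $x$ if $a(x)\ne0$. Its *rotation field* is $V=u\partial_v-v\partial_u$.

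A nonsingular point $x\in X$ is *flexible* if the rotation fields of the circle charts at $x$ span $T_xX$.

The flexible points form an open $\operatorname{Aut}(X)$-invariant subset $X^{\rm fl}\subset X_{\rm reg}$.

**Theorem 1.** *Let $X$ be a variety of dimension $n\ge2$. Let $\varphi$ be a diffeomorphism of $X_{\rm reg}$ that is joined to the identity by an isotopy supported in a compact subset of $X^{\rm fl}$. Let $S\subset X^{\rm fl}$ be finite and let $k\ge0$. Then there are $g_j\in\operatorname{Aut}(X)$ that converge to $\varphi$ in $C^\infty$ on compact subsets of $X_{\rm reg}$ and have the same $k$-jet as $\varphi$ at every point of $S$.*

**Corollary 2.** *Let $n\ge2$ and let $U$ be a connected component of $X^{\rm fl}$. Let $\iota:P\to Q$ be an isomorphism of $\mathbb R$-schemes between finite subschemes supported in $U$. If $U$ is orientable, assume that $d\iota$ preserves orientation at the points where $P$ has embedding dimension $n$. Then $\iota$ extends to an automorphism of $X$.*

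For curvilinear subschemes the orientation condition is empty.

**Theorem 3.** *Let $n=\dim X\geq 2$. Every point of $X$ is flexible in each of the following cases.*

1. *$X$ is a homogeneous space of a connected compact Lie group, realized as an orbit in a real linear representation.*
2. *$X$ is obtained from $S^n$ or $\mathbb{RP}^n$ by successively blowing up real points, possibly infinitely near.*
3. *$X$ is a nonsingular geometrically rational surface with at most three connected components.*
4. *$X$ is a product of circles and of varieties all of whose points are flexible.*

*Moreover, all points outside the exceptional locus are flexible on:*

5. *the blow-up of a variety in (2) along any proper closed subscheme;*
6. *the blow-up of a variety in (1)–(4) along any finite subscheme.*

Corollary 2, with (3) and (6), contains the transitivity theorems of [HM10]; for the singular case use [HM10, Theorem 5.4]. For nonsingular rational surfaces, our addition to [KMa] is the interpolation of arbitrary jets. By (3) and [BM], a nonsingular surface has the approximation and interpolation property of Theorem 1 everywhere if and only if it is geometrically rational with at most three components.

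In dimension three, rationality is no longer enough.

**Theorem 4.** *Let $B$ be the blow-up of $\mathbb P^2_{\mathbb R}$ at $m\ge7$ distinct real points, and let $\pi:\mathcal X_0=\mathbb P(T_B)\to B$ be the bundle of tangent directions. Let $\mathcal X_1$ be the blow-up of $\mathcal X_0$ at any real point. Both are smooth projective threefolds, rational over $\mathbb R$. Put $X_s=\mathcal X_s(\mathbb R)$.*

1. *Every automorphism of $X_0$ maps fibres of $\pi$ to fibres of $\pi$. In particular $\operatorname{Aut}(X_0)$ is not $2$-transitive.*
2. *Some point of $X_1$ is fixed by every automorphism of $X_1$.*

*In neither case does the closure of $\operatorname{Aut}(X_s)$ contain the identity component of $\operatorname{Diff}(X_s)$.*

We do not claim that the bound $7$ is optimal. We do not know whether analogous examples exist in dimension at least four.

**Sources of the methods.** The automorphisms in §2 generalize the twisting maps of [HM09]. Flexibility is modelled on [AFKKZ]. The bracket computation in §3 is in the style of Andersén–Lempert theory, especially [KK], and Step 3 there goes back to [SP]. The proof of Theorem 4 combines Kollár's real minimal model program [Ko] with the Hacon–McKernan approach to the Sarkisov program [HMc]. It is independent of §§2–4.

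## 2. Twists

Fix a circle chart and put $w=u+iv$. Since $\mathcal O(\mathcal X_a)=\mathcal O(\mathcal X)[1/a]$, we can choose $\rho=(\rho_1,\dots,\rho_l)$ with
$$\rho_i\in\Lambda\cap\mathcal O(\mathcal X),\qquad \rho_1=a,\qquad \Lambda=\mathbb R[\rho][1/a].$$
Then $\rho:X\to\mathbb R^l$ is regular, and its nonempty fibres in $\{a\ne0\}$ are the circles $|w|^2=r$. If $x\in X_{\rm reg}$ and $a(x)\neq 0$, the circle through $x$ lies in $X_{\rm reg}$ and $\ker d\rho_x=\mathbb RV(x)$. Multiplying $w$ by a constant of modulus one changes neither $\rho$ nor $V$.

**Lemma 5.** *There is an integer $e$ with the following property. For all $p,q\in a^e\mathbb R[\rho]$, the substitution that fixes $\Lambda$ and sends*
$$w\longmapsto \frac{(1+itp)\,w+trq}{tq\,w+1-itp}$$
*defines, for small real $t$, an automorphism $g_t$ of $X$. The map $(t,x)\mapsto g_t(x)$ is regular for small $t$, and its velocity at $t=0$ is $2(p-qv)V$.*

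*Proof.* Put $\delta=1-itp+tqw$. The substitution is $w\mapsto w\bar\delta/\delta$, so it preserves the equation $w\bar w=r$. Moreover
$$g_t^*w-w=2it(p-qv)\,w/\delta, \tag{1}$$
which gives the velocity. The matrix of the substitution is $I+tE$ with $E^2=(rq^2-p^2)I$. Hence $g_t$ is birational with inverse $g_{-t}$. It remains to prove regularity, including along $\{a=0\}$.

Choose an affine open set $\operatorname{Spec}A\subset\mathcal X$ containing all real points, and generators $x_j$ of $A$. Put $A_1=\mathcal O(\mathcal X_a)\subset A[1/a]$. The ideal
$$\{h\in A_1: hx_j\in A_1\text{ for all }j\}$$
has no zero on $\operatorname{Spec}A[1/a]$. So there are finitely many $h_i$ in this ideal and $c_i\in A[1/a]$ with $\sum c_ih_i=1$. Put $h_{ij}=h_ix_j\in A_1$, so that $\sum_i c_ih_{ij}=x_j$.

For $e$ large, $\delta\bar\delta\in1+tA[t]$. Put $A'=A[t,1/(\delta\bar\delta)]$. Each $h\in A_1$ is a polynomial in $u,v$ over $\Lambda$. Thus (1) shows that, for fixed $h\in A_1$ and $c\in A[1/a]$, we have $c\,(g_t^*h-h)\in tA'$ once $e$ is large. The required size of $e$ does not depend on $p,q$. For $e$ large we therefore get
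$$g_t^*x_j=\frac{\sum_ic_i\,g_t^*h_{ij}}{\sum_ic_i\,g_t^*h_i}\in\frac{x_j+tA'}{1+tA'}.$$
Since $X$ is compact, no denominator vanishes on $X$ for small $t$. ∎

## 3. Proof of Theorem 1

Put $M=X_{\rm reg}$. Give the space $\operatorname{Vect}(M)$ of smooth vector fields the topology of $C^\infty$ convergence on compact sets. Let $L\subset \operatorname{Vect}(M)$ be the set of initial velocities of smooth paths $g_t$ in $\operatorname{Aut}(X)$ with $g_0=\mathrm{id}$, and let $\mathfrak g$ be its closure.

Composing, rescaling and conjugating paths shows that $L$ is an $\operatorname{Aut}(X)$-invariant vector space. If $g_t$ has velocity $\xi$ and $\eta\in L$, then $[\xi,\eta]=\frac{d}{dt}g_t^*\eta|_{t=0}\in\mathfrak g$. So $\mathfrak g$ is an $\operatorname{Aut}(X)$-invariant Lie algebra.

For every circle chart, Lemma 5 gives
$$fV,\ fvV\in L\qquad\text{for all } f\in a^e\mathbb R[\rho]. \tag{2}$$
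Approximating $F/\rho_1^e$ by polynomials gives
$$F(\rho)V\in\mathfrak g\qquad\text{for all } F\in C_c^\infty(\mathbb R^l\setminus\{\rho_1=0\}). \tag{3}$$

**Proposition 6.** *$\mathfrak g$ contains every smooth vector field with compact support in $X^{\rm fl}$.*

*Proof.* Fix $x\in X^{\rm fl}$. By partitions of unity, it suffices to treat fields supported near $x$. Choose $n$ circle charts at $x$ whose rotation fields form a basis of $T_xX$. Consider any two of them, with data $(a,\rho,V)$ and $(b,\sigma,W)$. The letters $u,v,w,r$ refer to the first chart, and $e$ is large enough for both.

*Step 1. For a small neighbourhood $O$ of $x$, the restrictions of elements of $\mathfrak g$ are dense in $\operatorname{Vect}(O)$.*

Rotate $w$ so that $u(x)\ne0$. The map $(\rho,\sigma)$ is an immersion at $x$. Take $O$ so small that $(\rho,\sigma)$ embeds it and $a,b,u$ have no zero on it. Then the products $ff'$, with $f\in a^e\mathbb R[\rho]$ and $f'\in b^e\mathbb R[\sigma]$, span a dense subspace of $C^\infty(O)$.

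Let $\mathfrak h$ be the closure of $\mathfrak g|_O$. For $\xi\in\{V,vV\}$ and $h\in C^\infty(O)$, put
$$D_\xi(h)=\xi(h)W-W(h)\xi+h[\xi,W].$$
Since $\xi(f)=0$ and $W(f')=0$, we have $D_\xi(ff')=[f\xi,f'W]$, which lies in $\mathfrak h$ by (2). By continuity, $D_\xi(h)\in\mathfrak h$ for all $h$. Expanding gives
$$D_V(vh)-D_{vV}(h)=h\,V(v)\,W=huW.$$
So $\mathfrak h\supset C^\infty(O)\,W$. As $n\ge2$, each of the $n$ rotation fields can play the role of $W$. For $O$ small they form a frame, so $\mathfrak h=\operatorname{Vect}(O)$.

*Step 2. Some $\eta\in\mathfrak g$ has compact support in $O$ and $\eta(x)\ne0$.*

Let $C$ and $C'$ be the fibres of $\rho$ and $\sigma$ through $x$. They are distinct analytic circles, so $C\cap C'$ is finite.

Now rotate $w$ so that $u(x)=0$, and apply Lemma 5 with $q=a^e$ and $p=v(x)a^e$. On $C$ we have $p^2=rq^2$. So the $g_t$ act on $C$ as a parabolic one-parameter group whose only fixed point is $x$. For small $t\ne0$, the automorphism $g=g_t$ therefore satisfies
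$$\rho\circ g=\rho,\qquad g(x)=x,\qquad C\cap C'\cap g(C')=\{x\}.$$

Choose bump functions $F$ and $F'$ equal to $1$ near $\rho(x)$ and $\sigma(x)$ respectively. Choose an affine-linear function $y$ of $\rho$ with $y(x)=0$ and $W(y)(x)=1$. Put
$$\xi=F'(\sigma)W,\qquad \eta=\big[g_*\xi,\,[\xi,\,F(\rho)y^2V]\big].$$
If the supports of $F$ and $F'$ are small, then $\eta\in\mathfrak g$ by (3). As these supports shrink, the supports of the three fields in the bracket shrink to $g(C')$, $C'$ and $C$, because $X$ is compact. So we may assume that $\eta$ has compact support in $O$. Finally, $y\circ g=y$ gives $(g_*W)(y)(x)=1$, whence $\eta(x)=2V(x)\ne0$.

*Step 3. Conclusion.*

Let $\mathfrak i\subset\mathfrak g$ consist of the fields with compact support in $O$. By Step 1, $[\operatorname{Vect}(O),\mathfrak i]\subset\mathfrak i$.

Choose coordinates $x_1,\dots,x_n$ on a box in $O$ around $x$ in which $\eta=\partial_1$, and let $O'$ be a smaller box. Integrating in $x_1$ and cutting off, we see that every field on the larger box agrees on $O'$ with some $[\eta,\zeta]$, where $\zeta\in\operatorname{Vect}(O)$. So there are $\alpha_j,\beta_j\in\mathfrak i$ equal on $O'$ to $\partial_j$ and $x_j\partial_j$. For every $h\in C_c^\infty(O')$,
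$$2h\partial_j=[\alpha_j,\,x_jh\partial_j]-[\beta_j,\,h\partial_j]\in\mathfrak i.\qquad∎$$

**Approximation.** If a path $g_t$ has velocity $\xi$, then $(g_{1/j})^j$ converges to the time-one flow of $\xi$, in $C^\infty$ near every compact set on which that flow is defined. This is the convergence of Euler's method, applied to the induced maps on jet bundles.

Flows depend continuously on vector fields. So, by Proposition 6, the flow of every field with compact support in $X^{\rm fl}$ is a limit of automorphisms. The diffeomorphism $\varphi$ is the time-one map of a time-dependent field with support in a compact subset of $X^{\rm fl}$. Hence it is a limit of finite compositions of such flows. This gives $h_j\in\operatorname{Aut}(X)$ with $h_j\to\varphi$.

**Interpolation.** Let $J$ be the finite-dimensional space of $k$-jets along $S$ of vector fields. By Proposition 6, the image of $L$ in $J$ is a dense subspace, so it is all of $J$. Choose paths $g^1_t,\dots,g^d_t$ whose velocities map to a basis of $J$, and put
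$$\Phi_\tau=g^1_{\tau_1}\circ\dots\circ g^d_{\tau_d}.$$

The tangent space at the identity to the manifold of $k$-jets along $S$ of maps $M\to M$ is $J$. Hence $\tau\mapsto j^k_S\Phi_\tau$ is a local diffeomorphism at $\tau=0$. The jets $j_S^k(h_j^{-1}\circ\varphi)$ tend to the jet of the identity. For large $j$ they therefore equal $j^k_S\Phi_{\tau(j)}$, with $\tau(j)\to0$. The automorphisms $h_j\circ\Phi_{\tau(j)}$ prove Theorem 1. ∎

**Proof of Corollary 2.** Let $P$ have embedding dimension $d$ at $x$. Choose local coordinates at $x$ and at $\iota(x)$ whose last $n-d$ members vanish on $P$ and on $Q$ respectively. Represent $\iota$ by polynomials in the first $d$ coordinates, and match the remaining coordinates up to sign. This gives a germ of a diffeomorphism inducing $\iota$. If $U$ is orientable, the germ can be taken to preserve orientation: by hypothesis if $d=n$, and by the choice of a sign if $d<n$.

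The manifold $U$ is connected of dimension at least two. By the disc theorem, these finitely many germs extend to one diffeomorphism that is compactly isotopic to the identity in $U$. Apply Theorem 1 with $k$ at least the length of $P$. ∎

## 4. Proof of Theorem 3

**(1)** An orbit of a compact linear group is a real algebraic set contained in a sphere. Let $A$ be its ring of polynomial functions. Then $A_{\mathbb C}$ is a domain, because the orbit is a connected analytic manifold.

A circle subgroup acting nontrivially defines a $\mathbb Z$-grading of $A_{\mathbb C}$. The degrees that occur are closed under addition and, by conjugation, under negation. So they form a group $d\mathbb Z$ with $d>0$. Choose $w\ne0$ of degree $d$. Put $a=r=w\bar w$ and $\Lambda=A_0[1/a]$, where $A_0\subset A$ is the ring of invariants. Then $A_{\mathbb C}[1/a]=\Lambda_{\mathbb C}[w,w^{-1}]$. This is a circle chart whose rotation field is a nonzero constant multiple of the generator of the action.

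The Lie algebra of a compact group is spanned by the generators of finitely many circle subgroups. Hence a general point is flexible, and by homogeneity every point is.

**(2) and (5).** We first show that *$x$ is flexible whenever some birational regular map $f:X\to S^n$ is a local isomorphism at $x$.*

Let $\mathbb S\subset\mathbb A^{n+1}$ be the affine quadric defining $S^n$. The closure of the graph of $f$ gives a model $\mathcal X$ with a proper birational morphism to $\mathbb S$. This morphism is an isomorphism outside a closed set $\Sigma\subset\mathbb S$ with $\dim\Sigma\le n-2$ and $f(x)\notin\Sigma$.

Let $\Pi\subset\mathbb R^{n+1}$ be a general vector $2$-plane. By a dimension count, the closures of $f(x)+\Pi$ and $\Sigma$ in $\mathbb P^{n+1}_{\mathbb C}$ are disjoint. Write $(z,u,v)$ for orthonormal coordinates on $\Pi^\perp\times\Pi$. The projection $z$ is then finite on $\Sigma$, and its image does not contain $z(f(x))$. Choose a real polynomial $a_0(z)$ that vanishes on $\Sigma$ but not at $f(x)$. Put
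$$r=1-|z|^2,\qquad a=ra_0,\qquad\Lambda=\mathbb R[z][1/a].$$
This is a circle chart at $x$. Its rotation field spans the line $\Pi\cap f(x)^\perp$, and these lines span the tangent space as $\Pi$ varies. So $x$ is flexible.

Next we show that every point of a variety in (2) admits such a map $f$. Stereographic projection identifies $\mathbb{RP}^n$ biregularly with the blow-up of $S^n$ at a point. Any hyperplane can be taken as the exceptional divisor, so the claim holds for $\mathbb{RP}^n$.

Suppose it holds for $X$, and let $X'$ be the blow-up of $X$ at $x$. At points off the exceptional divisor, compose with $X'\to X$. For the other points, take $f$ as above for $x$. It is an isomorphism over a neighbourhood of $f(x)$. So it induces a regular birational map $X'\to\operatorname{Bl}_{f(x)}S^n\cong\mathbb{RP}^n$, which is a local isomorphism along the exceptional divisor. Now use the case of $\mathbb{RP}^n$.

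This proves (2). Composing with the blow-down proves (5).

**(3)** A nonsingular rational surface is isomorphic to the torus or to a blow-up of $S^2$ at points [HM09], so it is covered by (1) and (2).

Suppose $X$ has two or three components. By the classification of minimal surfaces and the affine form of minimal conic bundles [BM, §§3–4], $X$ is obtained by blowing up real points on a compact affine surface $u^2+v^2=r(z)$, where $r$ is a polynomial in one variable. Let the $z_i$ be the values of $z$ at the centres. Then $a=r(z)\prod(z-z_i)$ defines a circle chart meeting every component. By [BM, Theorem 1], $\operatorname{Aut}(X)$ is $2$-transitive on each component. So there is a circle chart at every point.

If $x$ were not flexible, no point of its component would be. The rotation fields would then define a smooth line field on that component, invariant under the stabilizer of $x$. This stabilizer would preserve the leaf through $x$, which is a circle. That contradicts $2$-transitivity.

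**(4)** The circle has an obvious circle chart. The product of a circle chart of one factor with affine models of the other factors is a circle chart of the product.

**(6)** Let $F\subset X$ be the real support of the subscheme, and let $x\notin F$. Take a circle chart at $x$, and let $C$ be its circle through $x$. By Theorem 1, some automorphism has the $1$-jet of the identity at $x$ and moves $F$ off $C$. Pulling the chart back by it, we may assume $C\cap F=\emptyset$ without changing $V(x)$.

Then $\rho(x)\notin\rho(F)$. Multiply $a$ by a polynomial in $\rho$ that vanishes on $F$ but not at $x$. The blow-up of the model along the part of the subscheme supported on $F$ is now an isomorphism over $\mathcal X_a$, so the chart lifts. The nonreal part of the subscheme does not affect the real locus. ∎

## 5. Proof of Theorem 4

Schemes, divisors and Picard numbers $\rho(\cdot)$ are now taken over $\mathbb R$. Homology and cohomology have coefficients in $\mathbb F_2$. We use the standard theory of the minimal model program (MMP) [KMo, BCHM]; see [Ko] for the MMP over $\mathbb R$. We also use the following four results.

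**(K)** [Ko, Theorem 1.2]. Let $Z$ be a smooth projective real threefold with $Z(\mathbb R)$ orientable, and let $Y$ be a result of the MMP of $Z$ over $\mathbb R$. The topological normalization of $Y(\mathbb R)$, which separates the local branches at singular points, is a closed PL $3$-manifold together with isolated points. The manifold $Z(\mathbb R)$ is obtained from it by discarding the isolated points, taking connected sums of components, and taking connected sums with copies of $S^1\times S^2$ and $\mathbb{RP}^3$.

**(C)** (Comessatti; see [BM, §3]). An orientable component of the real locus of a smooth projective geometrically rational surface is a sphere, unless the whole real locus is a single torus.

**(P)** [Pr, Theorem 1.2]. If $(\mathbb Z/2)^d$ acts faithfully by birational maps on a rationally connected complex threefold, then $d\le6$.

**(H)** [HMc, Theorem 3.3(1),(2)]. Let $Z$ be smooth and projective, and let $A$ be an ample $\mathbb R$-divisor with $K_Z+A$ pseudoeffective. If $A'$ is close enough to $A$ and $K_Z+A'$ is pseudoeffective, then the map from $Z$ to the ample model of $K_Z+A$ factors through the ample model of $K_Z+A'$.

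The last result is stated over $\mathbb C$. It holds over $\mathbb R$ because ample models commute with field extension.

### 5.1. Topology of the examples

Put $N=X_0$. It is a circle bundle over $B(\mathbb R)$, the connected sum of $m+1$ projective planes. So $N$ is aspherical and irreducible, and $\pi_1(N)$ is torsion-free. By Leray–Hirsch,
$$\dim H^1(N)=m+2\ge9. \tag{4}$$
Every class in $H^1(N)$ is $w_1$ of an algebraic line bundle on $\mathcal X_0$. Indeed, a basis is given by $\mathcal O(1)$ and the pull-backs of a line and of the exceptional curves of $B$.

The canonical bundle of $\mathcal X_0$ is $\mathcal O(-2)\otimes\pi^*\omega_B^{\otimes2}$. Blowing up a point adds twice the exceptional divisor. So $K_{\mathcal X_s}$ is divisible by $2$, and $X_s$ is orientable, for $s=0,1$. Topologically, $X_1=N\#\mathbb{RP}^3$.

Fix $s\in\{0,1\}$. Let $Z$ be a smooth projective threefold with a birational morphism $Z\to\mathcal X_s$ that is an isomorphism over a Zariski neighbourhood of the real points. Let $p:Z\to\mathcal X_0$ be the induced morphism. Let $\psi:Z\dashrightarrow Y$ be any result of the MMP over $\mathbb R$, so that $Y$ is terminal and $\mathbb Q$-factorial. Let $Y^\circ\subset Y$ be the open set over which all the steps are isomorphisms. We also regard $Y^\circ$ as an open subset of $Z$.

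**Lemma 7.** *The set $Y(\mathbb R)\setminus Y^\circ(\mathbb R)$ is finite.*

*Proof.* Otherwise $Y\setminus Y^\circ$ contains an irreducible curve $\Gamma$ with infinitely many real points. The threefold $Y$ is smooth at the generic point of $\Gamma$. The exceptional divisor $E$ of the blow-up there has discrepancy $1$ over $Y$ and has Zariski dense real points.

Discrepancies do not decrease during the MMP, and they increase strictly over the modified locus [KMo, Lemma 3.38]. So $E$ has discrepancy less than $1$ over the smooth threefold $Z$. Hence $E$ is a divisor on $Z$.

Since $K_{\mathcal X_s}$ is divisible by $2$, there is a rational $3$-form $\omega$ of even order along every prime divisor of $Z$ with Zariski dense real points. Near a general real point of $\Gamma$, write $\omega=h\,\omega_0$, where $\omega_0$ generates the canonical sheaf of $Y$. Every divisor of $Y$ comes from $Z$, so $h$ does not change sign there. Therefore its order along $\Gamma$ is even. But then $\operatorname{ord}_E\omega=1+\operatorname{ord}_\Gamma h$ is odd, a contradiction. ∎

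By (K) and the uniqueness of prime decompositions of $3$-manifolds, one component $N'$ of the normalization of $Y(\mathbb R)$ is homeomorphic to $N$ or to $N\#\mathbb{RP}^3$. By Lemma 7, $N^\circ=N'\cap Y^\circ(\mathbb R)$ has finite complement in $N'$. Removing small open balls around the missing points gives a compact submanifold $N'_0\subset Z(\mathbb R)$. Since $\pi_2(N)=0$, the map $p|_{N'_0}$ extends to a continuous map
$$c:N'\to N.$$

Every sphere in $N$ or $N\#\mathbb{RP}^3$ separates, and one side is a ball or a punctured $\mathbb{RP}^3$. Since $N_0'$ contains the summand $N$, the components of $Z(\mathbb R)\setminus N_0'$ are of this kind. Any map to $N$ from such a piece, or from the piece capped by a ball, is null-homotopic, because $N$ is aspherical with torsion-free fundamental group. Call a subset of $N'$ *small* if $c$ is null-homotopic on it. We obtain two facts:

* $c$ has the same degree as $p$, namely $\pm1$;
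* every sphere in $N'$ separates and has a small side.

A Weil divisor $D$ on $Y$ gives a real line bundle on $N^\circ$, hence a class in $H^1(N^\circ)=H^1(N')\cong H_2(N')$. If $D$ is effective, this homology class is supported on the preimage of $D(\mathbb R)$. Applying $c_*$ defines a homomorphism
$$\operatorname{cl}:\operatorname{Cl}(Y)/2\longrightarrow H_2(N).$$

**Lemma 8.** *The map $\operatorname{cl}$ is surjective. In particular its rank is at least $9$.*

*Proof.* Let $\alpha\in H^1(N)$, and write $\alpha=w_1(\mathcal L)$ with $\mathcal L$ algebraic. Extend $p^*\mathcal L|_{Y^\circ}$ to a divisor class $D$ on $Y$. Its class in $H^1(N')$ is $c^*\alpha$. So $\operatorname{cl}(D)=c_*(c^*\alpha\cap[N'])=\alpha\cap[N]$. Now use Poincaré duality and (4). ∎

### 5.2. Excluding Fano fibrations over a point or a curve

**Proposition 9.** *Let $f:Y\to T$ be a morphism to a normal projective $\mathbb R$-scheme with $f_*\mathcal O_Y=\mathcal O_T$ and $\rho(Y/T)\le2$. Suppose there is a big effective $\mathbb R$-divisor $\Delta$ such that $(Y,\Delta)$ is klt and $K_Y+\Delta\equiv_T0$. Then $\dim T\ge2$.*

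*Proof.* Since $\Delta$ is big, $Y$ is of Fano type over $T$. That is, $-(K_Y+\Delta')$ is $f$-ample for some klt boundary $\Delta'$.

*Suppose $T$ is a point.* The group $\operatorname{Cl}(Y)$ is a quotient of $\operatorname{Pic}(Z)$, so it is finitely generated. Its rank is $\rho(Y)\le2$, and it injects into $\operatorname{Cl}(Y_{\mathbb C})$.

A subgroup $(\mathbb Z/2)^d$ of $\operatorname{Cl}(Y_{\mathbb C})$ defines a connected Galois cover of $Y_{\mathbb C}$ with group $(\mathbb Z/2)^d$, étale in codimension one. This cover is again of Fano type, hence rationally connected [Zh]. By (P), $d\le6$. So $\dim\operatorname{Cl}(Y)/2\le8$, contradicting Lemma 8.

*Suppose $T$ is a curve.* Since $Y$ is rational, $T=\mathbb P^1_{\mathbb R}$. The general fibre is a smooth surface of Fano type, so it is geometrically rational. Hence the Picard group of the generic fibre is free, of some rank $d\ge1$. If $n_t$ is the number of irreducible components of the fibre over a closed point $t$, then
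$$d+\sum_t(n_t-1)=\rho(Y/T)\le2.$$

The group $\operatorname{Cl}(Y)$ is generated by $d$ horizontal classes and the components of fibres. By the inequality, the horizontal generators and the components of reducible fibres number at most $3$ in total. Components of fibres over nonreal points have no real points, so $\operatorname{cl}$ kills them. An irreducible fibre $\mu G$ over a real point, with $\mu$ odd, contributes only the class of a general fibre. Together with the following claim, this shows that $\operatorname{cl}$ has rank at most $3+1+2=6$, contradicting Lemma 8.

**Claim.** *At most two fibres over real points have the form $\mu G$ with $G$ prime, $\mu$ even and $\operatorname{cl}(G)\ne0$.*

Suppose there are three, over $t_1,t_2,t_3\in\mathbb R\subset\mathbb{RP}^1$. Write $f$ also for the induced map $N'\to\mathbb{RP}^1$. Choose disjoint closed intervals $I_i\subset\mathbb R$ around the $t_i$, with general endpoints. Each $f^{-1}(I_i)$ is a compact $3$-manifold with boundary, and it carries a homology class that $c_*$ does not kill. So it has a connected component $N_i$ that is not small.

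The function $f-t_i$ vanishes to even order along its only zero divisor. So it does not change sign on the connected manifold $N_i$. Hence $\partial N_i$ lies in the fibre over a single endpoint $s_i$ of $I_i$. It is nonempty, because $N_i\ne N'$, and it is orientable. By (C), either $\partial N_i$ is a union of spheres, or it is a torus equal to all of $f^{-1}(s_i)$.

In the first case, the small side of each sphere is the side away from $N_i$. For $j\neq i$, the connected set $N_j$ then lies in one of these small sides, which is impossible.

So $\partial N_i=f^{-1}(s_i)$ is connected for each $i$. It follows that $U=N'\setminus(N_1\cup N_2\cup N_3)$ is connected. The connected set $f(U)\subset\mathbb{RP}^1$ avoids the three points $s_1,s_2,s_3$, but its closure contains all three. This is impossible in a circle, which proves the claim and the proposition. ∎

### 5.3. Invariance of the fibration

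**Proposition 10.** *Every $g\in\operatorname{Aut}(X_s)$ preserves the subfield $\mathbb R(B)\subset\mathbb R(\mathcal X_s)$.*

*Proof.* The birational map $g$ is an isomorphism between Zariski neighbourhoods of the real locus. Resolve the singularities of the closure of its graph, without changing the smooth locus. This gives a threefold $Z$ as in §5.1, with two birational morphisms $q_0$ and $q_1=g\circ q_0$ to $\mathcal X_s$. Let $p_0,p_1:Z\to\mathcal X_0$ be the induced morphisms, and put $F_i=p_i^*\mathbb R(B)\subset\mathbb R(Z)$. We must show that $F_0=F_1$.

Call an ample class $A\in N^1(Z)_{\mathbb R}=\operatorname{Pic}(Z)_{\mathbb R}$ *critical* if $K_Z+A$ is pseudoeffective but not big. Since $K_Z$ is not pseudoeffective, every ample ray contains exactly one critical class, and this class depends continuously on the ray.

For critical $A$, let $T_A$ be the ample model of $K_Z+A$, and put $F(A)=\mathbb R(T_A)$. This subfield is algebraically closed in $\mathbb R(Z)$ and has transcendence degree at most $2$. By (H), $F(A)\subset F(A')$ for all critical $A'$ near $A$. Hence
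$$\dim T_A=2\quad\Longrightarrow\quad F(A')=F(A)\ \text{ for all critical }A'\text{ near }A. \tag{5}$$

*Step 1. Each $F_i$ occurs as $F(A)$ on an open set of rays.*

Choose an ample divisor $D$ on $B$ such that $H=-K_{\mathcal X_0}+\pi^*D$ is ample. Choose an effective $p_i$-exceptional divisor $E_i$ with $-E_i$ relatively ample. For small $\varepsilon>0$, the class $A_i=p_i^*H-\varepsilon E_i$ is ample, and
$$K_Z+A_i=p_i^*\pi^*D+(K_Z-p_i^*K_{\mathcal X_0}-\varepsilon E_i).$$
The last term is effective and $p_i$-exceptional, since $\mathcal X_0$ is smooth. So $A_i$ is critical and $F(A_i)=F_i$. By (5), the same holds for nearby critical classes.

*Step 2. Choice of a general plane.*

There are countably many rational affine subspaces of $N^1(Z)_{\mathbb R}$ of codimension at least $3$. The linear span of each has codimension at least $2$, so it meets a general vector $2$-plane only at $0$. After a small perturbation of $A_0$ and $A_1$ among critical classes, we may assume that they span a plane $\Pi$ in which no nonzero vector lies on any of these affine subspaces.

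*Step 3. Every critical $A\in\Pi$ has $\dim T_A=2$.*

Represent $A$ by a general effective $\mathbb R$-divisor with $(Z,A)$ klt. Run the $K_Z$-MMP over $\mathbb R$ with scaling of $A$. It ends with a map $\psi:Z\dashrightarrow Y$ to a Mori fibre space. The final value of the scaling parameter is the pseudoeffective threshold, which is $1$.

Put $\Delta=\psi_*A$. The map $\psi$ is $(K_Z+A)$-nonpositive, the pair $(Y,\Delta)$ is klt, $\Delta$ is big, and $K_Y+\Delta$ is nef. By the base point free theorem [BCHM, Theorem 3.9.1], $K_Y+\Delta$ is semiample. It defines the ample model $Y\to T_A$, and $K_Y+\Delta\equiv_{T_A}0$.

The map $\psi_*:N^1(Z)_{\mathbb R}\to N^1(Y/T_A)_{\mathbb R}$ is surjective and defined over $\mathbb Q$. So
$$\{A':\ K_Y+\psi_*A'\equiv_{T_A}0\}$$
is a rational affine subspace of codimension $\rho(Y/T_A)$. It contains $A$, so $\rho(Y/T_A)\le2$ by Step 2. Proposition 9 now gives $\dim T_A=2$.

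*Step 4. Conclusion.*

The critical classes in the cone spanned by $A_0$ and $A_1$ form an arc. By Step 3 and (5), $F(A)$ is locally constant along this arc. Hence $F_0=F_1$. ∎

### 5.4. End of the proof

By Proposition 10, every automorphism of $X_s$ preserves, on a dense open set, the line field tangent to the fibres over $B$.

On $X_0$ this line field is defined everywhere, so it is preserved everywhere. Its leaves are the real fibres of $\pi$. This proves (1).

For $X_1$, choose local coordinates $(x,y,z)$ at the centre of the blow-up in which $\pi=(x,y)$. In the chart $(x,y,z)=(x_1,x_1y_1,x_1z_1)$, the line field is spanned by $\partial_{z_1}$. The chart with $x$ and $y$ exchanged is similar. In the remaining chart $(x,y,z)=(x_1z_1,y_1z_1,z_1)$, it is spanned by
$$z_1\partial_{z_1}-x_1\partial_{x_1}-y_1\partial_{y_1}.$$
So the line field extends continuously to every point of $X_1$ except the origin of this last chart. Every automorphism must fix that point. This proves (2).

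Preserving the fibration and fixing a point are closed conditions, and each fails for some diffeomorphism isotopic to the identity. This proves the last assertion of Theorem 4. ∎
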